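\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp Mass Lower Bounds for ALF Manifolds]{Sharp Mass Lower Bounds for Asymptotically Locally Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp inequality $m\geq\frac{\ell}{2}|\deg(\E)|$ for an asymptotically locally flat (ALF) end $\E$ of a complete manifold with nonnegative scalar curvature, with equality only for the multi-Taub-NUT spaces and the flat product. This confirms a prediction of Khuri-Wang, and replaces their symmetry assumption by a weaker topological one. The inequality is also obtained for a class of nonspin negative definite manifolds, and for all isometric circle actions that rotate the fibers at infinity and fix no surface. It fails whenever a surface is fixed. Finally, in each dimension $n\geq 4$ we determine which one-ended manifolds asymptotic to $\R^{n-1}\times S^1$ satisfy the positive mass theorem. For ends of nonzero degree the same criterion holds after one connected sum with $S^2\times S^2$.
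\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The positive mass theorem of Schoen-Yau \cite{SY1} and Witten \cite{Witten1} can fail when one direction at infinity is a circle of fixed length. Indeed, $\R^2\times S^2$ carries complete scalar flat metrics of this type with arbitrarily negative mass \cite{BH}; see also \cite{Witten2}. For ends modeled on $\R^{n-1}\times S^1$, positivity was recovered under a spin condition by Minerbe \cite{Minerbe1}, following related work of Dai \cite{Dai}. It was obtained for $n\leq 7$ by Liu-Shi-Zhu \cite{LSZ} and Chen-Liu-Shi-Zhu \cite{CLSZ} when the circle is not contractible. Khuri-Wang \cite{KW} treated nontrivial circle bundles in the presence of a $U(1)$ symmetry, and found that the degree of the bundle forces the mass to be positive. More recently, Alaee-Khuri-Kunduri \cite{AKK} have compared the mass of a toric manifold with that of the instanton having the same rod structure, and Kim-Ozuch \cite{KO} have related positive mass statements to Ricci flow. Our purpose is to find the optimal form of the Khuri-Wang inequality, and the topological conditions behind it. All manifolds are smooth, connected, and oriented.

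\begin{definition}
Let $\mathcal{S}\to S^{n-2}$, $n\geq4$, be a principal $U(1)$ bundle with generator $V$ and connection form $\tau$, where $\tau=d\theta$ is trivial if $n\geq5$. An \emph{ALF end} of $(M^n,g)$ is a closed region $\E\cong[r_0,\infty)\times\mathcal{S}$ on which $R_g$ is integrable and
\[
|\mathring\nabla^l(g-g_0)|_{g_0}=O(r^{-q-l}),\quad l=0,1,2,\qquad g_0=dr^2+r^2g_{S^{n-2}}+\ell^2\tau^2 .
\]
Here $\ell>0$, $q>(n-3)/2$, and $\mathring\nabla$ is the connection of $g_0$. An \emph{ALF manifold} is the union of a compact set and finitely many disjoint ALF ends.
\end{definition}

This covers both the AF and the ALF manifolds of \cite{KW}. Let $\mathcal{S}_r$ be the level sets of $r$, with the boundary orientation, and put $c_0=2\pi\ell\,|S^{n-2}|$. As in \cite{KW}, the mass and the degree of $\E$ are
\[
m=\lim_{r\to\infty}\frac{1}{c_0}\int_{\mathcal{S}_r}\star_{g_0}\left(\dv_{g_0}g-d\tr_{g_0}g\right),\qquad \deg(\E)=\frac{1}{4\pi^2}\int_{\mathcal{S}_r}\tau\wedge d\tau,
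\]
with $\deg(\E)=0$ when $n\geq5$. For the invariance of the mass see \cite[Proposition 2.8]{KW} and \cite{Minerbe1}. The \emph{multi-Taub-NUT} space with $k$ distinct centers $x_i\in\R^3$ has metric
\[
W dx^2+W^{-1}\ell^2\tilde\tau^2,\qquad W=1+\frac{\ell}{2}\sum_{i=1}^k\frac{1}{|x-x_i|},\qquad \ell\, d\tilde\tau=\star dW.
\]
Its mass integrand is $-\partial_rW$ to leading order, so that $m=k\ell/2$, while $|\deg(\E)|=k$.

In \cite[Theorems 1.5 and 1.7]{KW} it is shown that $m\geq\frac{\ell}{16}|\deg(\E)|$ if $R_g\geq0$ and there is an \emph{almost free} $U(1)$ action, that is, an isometric action which is asymptotic to the fiber rotation and is free off a finite set. The authors suggest that the best constant is $1/2$, attained only by multi-Taub-NUT. We prove this without symmetry.

Let $X_1,\dots,X_{n-1}$ be the horizontal lifts to $\E$ of the coordinate fields on $\R^{n-1}$, and let $X_n=\ell^{-1}V$. After reflecting a coordinate if necessary, this frame is positively oriented. Along a fiber $\gamma$ it defines a class $\hat\gamma\in\pi_1(\mathcal{F})$, where $\mathcal{F}$ is the oriented frame bundle of $M$. Let $\epsilon\in\pi_1(\mathcal{F})$ be the class of a full rotation of one frame. It is central, $\epsilon^2=1$, and $\epsilon\neq1$ exactly when the universal cover of $M$ is spin.

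\begin{definition}
A spin structure is \emph{periodic} on $\E$ if the frame $(X_a)$ lifts to it. The end $\E$ is \emph{spin compatible} if $\epsilon$ is not an integer power of $\hat\gamma$.
\end{definition}

If $M$ has a spin structure which is periodic on $\E$, then $\E$ is spin compatible. This is so whenever $M$ admits an almost free action (Lemma \ref{quotientspin}).

\begin{theorem}\label{A}
Let $(M^n,g)$ be complete with $R_g\geq0$, and let $\E$ be a spin compatible ALF end. Then
\begin{equation}\label{main}
m\geq\frac{\ell}{2}|\deg(\E)|.
\end{equation}
Equality holds if and only if $(M^n,g)$ is isometric to $\R^{n-1}\times S^1$, or to a multi-Taub-NUT space with $|\deg(\E)|$ centers.
\end{theorem}

Nothing is assumed about the other ends. Inequality \eqref{main} is the Riemannian form of the Bogomolny bound for Kaluza-Klein monopoles, and the idea that the charge enters through Witten's boundary term belongs to the physics literature; see Gibbons-Perry \cite{GP} and Lee-Sorkin \cite{LS}. The next two results extend \eqref{main} to manifolds with no spin cover. The first settles the symmetric case.

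\begin{theorem}\label{B}
Let $U(1)$ act smoothly on $M^4$ with generator $T$.
\begin{enumerate}[(i)]
\item Let $g$ be a complete invariant metric with $R_g\geq0$, having an ALF end on which $|T-V|+r|\mathring\nabla(T-V)|=O(r^{-q})$. If the fixed points are isolated, then the conclusions of Theorem \ref{A} hold. Arbitrary finite isotropy groups are allowed.
\item Suppose that $M^4$ is the union of a compact set and a model end on which $T=V$. If the fixed set contains a surface, then the mass is unbounded below on $M^4$, even among invariant metrics.
\end{enumerate}
\end{theorem}

Here and below, the mass is called \emph{unbounded below} on a manifold if there are ALF metrics with nonnegative scalar curvature, asymptotic to one fixed model $g_0$, whose masses tend to $-\infty$.

If $M^4$ has a single end, collapsing the fibers at infinity gives a closed manifold $\overline M=M\cup\Sigma_\infty$. The sphere $\Sigma_\infty$ has self-intersection $\deg(\E)$.

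\begin{theorem}\label{C}
Let $(M^4,g)$ be a one-ended ALF manifold with $R_g\geq0$, oriented so that $\deg(\E)=-k<0$. Assume that $\overline M$ is negative definite and that, modulo torsion, $[\Sigma_\infty]$ is a sum of $k$ orthogonal classes of square $-1$. Then the conclusions of Theorem \ref{A} hold. The assumption on $[\Sigma_\infty]$ is automatic if $k\leq3$.
\end{theorem}

This applies to every metric on a blow-up of multi-Taub-NUT. It also completes the simply connected case of degree one, up to homeomorphism.

\begin{corollary}\label{degone}
Let $Y^4$ be closed and simply connected, and give $\R^4\#Y$ the Taub-NUT end, oriented to have degree $-1$. If $Y$ is spin or negative definite, then $m\geq\ell/2$ for all ALF metrics with $R_g\geq0$. Otherwise $Y$ is homeomorphic to a manifold $Y'$ such that the mass is unbounded below on $\R^4\#Y'$.
\end{corollary}

Our last theorem identifies the obstruction to positivity.

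\begin{theorem}\label{D}
Let $(M^n,g)$, $n\geq4$, be an ALF manifold with $R_g\geq0$, and let $\E$ be one of its ends.
\begin{enumerate}[(i)]
\item If $\hat\gamma\neq\epsilon$ then $m\geq0$, with equality only for $\R^{n-1}\times S^1$.
\item If $\hat\gamma=\epsilon$ and $\E$ is the only end, then the mass is unbounded below on $M\#(S^2\times S^{n-2})$. If also $\deg(\E)=0$, it is unbounded below on $M$ itself.
\end{enumerate}
\end{theorem}

For a single end of degree zero, the condition $\hat\gamma\neq\epsilon$ is therefore necessary and sufficient. In nonzero degree the connected sum cannot be omitted, as $\R^4\#\overline{\CP}{}^2$ shows. Part (i) contains \cite[Theorem 1.2]{KW}, where $n\leq7$ and a sphere $\{r,\theta=\mathrm{const}\}$ is null-homologous. Indeed, a level set of $\theta$ then extends to a locally finite cycle meeting a distant fiber once, so $\gamma$ is not contractible. For noncontractible $\gamma$, trivial bundles and $n\leq 7$, part (i) is due to \cite{LSZ,CLSZ}. For $n\geq8$ our proof uses the slicing theorem of Schoen-Yau \cite{SY3}.

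\begin{remark}
We do not know whether $\hat\gamma\neq\epsilon$ always implies \eqref{main}. It does if $\deg(\E)=0$, and also if $|\deg(\E)|=1$ since then $\hat\gamma=1$. When $|\deg(\E)|\geq2$ and none of Theorems \ref{A}--\ref{C} applies, we obtain only $m>0$.
\end{remark}

Section \ref{sec2} contains analytic preliminaries. Theorems \ref{A}, \ref{B}(i), \ref{C}, and \ref{D}(i) are proved in Sections \ref{sec3}, \ref{sec4}, \ref{sec5}, and \ref{sec6}, respectively. All metrics of negative mass are constructed in Section \ref{sec7}.

\section{Analysis on ALF Ends}\label{sec2}

We begin by fixing notation and recording some standard tools.

\subsection{The mass integrand}
Write $k=|\deg(\E)|$, and when $n=4$ orient $M$ so that $\deg(\E)=-k$. By decreasing $q$ we assume that $q<n-3$. The notation $O_j(r^{-s})$ includes the corresponding decay of $j$ derivatives, and $\|\cdot\|$ is the $L^2$ norm. Indices $a,b,c$ run from $1$ to $n$, while $i,j$ run from $1$ to $n-1$.

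The fields $X_a$ commute with $V$, are divergence free for $g_0$, and satisfy $\mathring\nabla X_a=O_1(r^{-1-q})$. If $h_{ab}=(g-g_0)(X_a,X_b)$ and $\nu$ is the outer unit normal of $\mathcal S_r$, then the mass integrand equals
\[
\mathbb{U}=(X_bh_{ab}-X_ah_{bb})\nu^a
\]
up to $O(r^{-1-2q})$. Errors of this size integrate to $o(1)$ over $\mathcal{S}_r$. When $n=4$, a change of $\tau$ alters $g_0$ by $V$-invariant terms, of order $r^{-1}$ in the $i4$ components and of order $r^{-2}$ otherwise. This affects neither the mass nor $\hat\gamma$. We may thus assume that $d\tau=\pm\frac k2dA_{S^2}$, and that $\tau=d\theta$ if $k=0$.

Let $g_s=\chi(r/s)g+(1-\chi(r/s))g_0$, where $\chi$ is a cut-off equal to $1$ on $[0,\frac43]$ and to $0$ on $[\frac53,\infty)$. The expansion
\begin{equation}\label{scal}
R_g=\dv_{g_0}(\dv_{g_0}g-d\tr_{g_0}g)+O(r^{-2-2q})
\end{equation}
holds uniformly for these metrics as well. Hence, on $A_s=\{s\leq r\leq2s\}$,
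\begin{equation}\label{cut}
R_{g_s}=O(s^{-2-q}),\qquad \int_{A_s}R_{g_s}=-c_0m+o(1)\quad\text{as }s\to\infty .
\end{equation}

\subsection{Two inequalities}
The one-dimensional Hardy inequality along the rays of $\E$, followed by the Poincar\'e inequality, gives for each compact $K\subset M$
\begin{equation}\label{hardy}
\int_\E r^{-2}u^2+\int_Ku^2\leq C_K\int_M|\nabla u|^2
\end{equation}
for all compactly supported $u\in H^1(M)$. By Kato's inequality this applies to sections of any bundle with a metric connection. The completion $\HH$ of $C_c^\infty$ in the norm $\|\nabla u\|$ is therefore contained in $H^1_{loc}$. On a one-ended ALF manifold, multiplication by a smooth tensor of size $o(r^{-1})$ is compact from $\HH$ to $L^2$.

Consider the part of $\E$ over a ball of radius $r/2$ centered at distance $r$ from the origin. On its universal cover, $r^{-2}g$ is $C^2$-close to a Euclidean metric, so scale invariant elliptic estimates are available. A ball of radius $r/4$ in the cover has multiplicity $O(r)$. Consequently, if $u\geq0$ and $\Delta u\geq-Cr^{-2}u$ then
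\begin{equation}\label{mean}
\sup_{\mathcal{S}_r}u^2\leq C'r^{1-n}\int_{A_{r/2}\cup A_r}u^2 .
\end{equation}

\subsection{Conformal changes}
Set $a_n=4(n-1)/(n-2)$.

\begin{lemma}\label{conformal}
Let $(M,g)$ be a one-ended ALF manifold, possibly with compact boundary. Let $b\in C_c^\infty(M)$ and $\Lambda>0$ satisfy $\Lambda^2\sup|b|\leq1$, and $\int_{\operatorname{supp}b}v^2\leq\Lambda^2\|\nabla v\|^2$ for all $v\in\HH$. Then there is $u>0$ with $\partial_\nu u=0$ on $\partial M$ such that $u^{4/(n-2)}g$ is ALF, has scalar curvature $u^{-4/(n-2)}(R_g-b)$, and has mass $\tilde m$ with
\[
\Big|c_0(\tilde m-m)+\int_Mb\,\Big|\leq\Lambda^2\|b\|^2 .
\]
\end{lemma}

\begin{proof}
No boundary condition is imposed on $\HH$. The Lax-Milgram theorem gives $v\in\HH$ such that $u=1+v$ solves the Neumann problem for $a_n\Delta u=bu$, and $\|\nabla v\|\leq\Lambda\|b\|$. By \eqref{mean}, $v\to0$ at infinity. The barrier $r^{-q}$ and Schauder estimates then yield $v=O_2(r^{-q})$. Testing the equation with $\min\{u,0\}$ shows that $u\geq0$, and $u>0$ by the strong maximum principle and the Hopf lemma. The integrand $\mathbb U$ changes by $-a_n\partial_\nu v$ to leading order. Thus $c_0(\tilde m-m)=-\int bu$, and $|\int bv|\leq\Lambda^2\|b\|^2$.
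\end{proof}

\subsection{Ricci flat manifolds}

\begin{lemma}\label{holonomy}
Let $(M,g)$ be complete and Ricci flat with an ALF end $\E$. Then $M\setminus\E$ is precompact. If $TM$ has a parallel frame, then $M=\R^{n-1}\times S^1$. If $n=4$, $k>0$, and $\Lambda^+$ has a parallel frame, then $M$ is multi-Taub-NUT with $k$ centers.
\end{lemma}

\begin{proof}
If $M$ had two ends, the Cheeger-Gromoll theorem would make it the product of a line and a compact manifold, contrary to the volume growth of $\E$. With a parallel frame, $M$ is the quotient of $\R^n$ by a discrete group of translations, which has rank one by volume growth.

In the last case $M$ is hyperk\"ahler. Minerbe \cite[Theorems 0.1 and 0.2, Section 2.1]{Minerbe2} shows that a complete hyperk\"ahler 4-manifold with cubic volume growth and faster than quadratic curvature decay is asymptotic to a circle fibration over $\R^3$ or $\R^3/\pm1$, and that in the first case it is $\R^3\times S^1$ or multi-Taub-NUT. Here the curvature is $O(r^{-2-q})$ and the tangent cone at infinity is $\R^3$. The number of centers is the order $k$ of $\pi_1(\E)$.
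\end{proof}

\section{The Spinorial Mass Formula}\label{sec3}

Here we compute Witten's boundary term on an ALF end, and deduce Theorem \ref{A}.

\subsection{The boundary term}
Let $U\supset\E$ be an open subset of $M$ with a spin structure that is periodic on $\E$, and let $D$ be its Dirac operator. Multiplying $(X_a)$ by the symmetric matrix $(\delta+h)^{-1/2}$ gives a $g$-orthonormal frame $(e_a)$, and a lift of this frame trivializes the spinor bundle on $\E$. We use the convention $e_a\cdot e_a=-1$. In dimension four, $\mathbb{S}^+$ is the bundle on which $e_1e_2e_3e_4=-1$, so that $\Lambda^+\cong\mathfrak{su}(\mathbb{S}^+)$.

A \emph{model spinor} is a smooth spinor $\psi_0$ supported in $\E$ which has constant components and unit length for large $r$. If $k>0$ it is required to lie in $\mathbb{S}^+$. Note that $\nabla\psi_0=O(r^{-1-q})$ is square integrable.

\begin{proposition}\label{witten}
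If $\psi=\psi_0+\xi$, where $\psi_0$ is a model spinor and $\xi\in C_c^\infty(U)$, then
\begin{equation}\label{identity}
\int_U\Big(|\nabla\psi|^2+\frac14R_g|\psi|^2-|D\psi|^2\Big)=\frac{c_0}{4}\Big(m-\frac{k\ell}{2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By the Lichnerowicz formula, the left-hand side equals
\begin{equation}\label{boundary}
\lim_{r\to\infty}\int_{\mathcal{S}_r}\operatorname{Re}\langle\nabla_\nu\psi_0+\nu\cdot D\psi_0,\psi_0\rangle .
\end{equation}
The first term vanishes because $|\psi_0|=1$. Let $\omega_{abc}=g(\nabla_{e_a}e_b,e_c)$, let $(e^a)$ be the dual coframe, and put
\[
\Theta=e^a\wedge de^a=-\omega_{abc}\,e^a\wedge e^b\wedge e^c .
\]
Separating the terms with three distinct indices gives
\[
D\psi_0=\tfrac14\omega_{abc}\,e_ae_be_c\cdot\psi_0=\tfrac12(\dv_g e_c)\,e_c\cdot\psi_0-\tfrac14\Theta\cdot\psi_0 .
\]
Since 2-forms act as skew-Hermitian operators, the integrand in \eqref{boundary} is
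\[
-\tfrac12\nu^c\dv_ge_c-\tfrac14\langle(\nu\wedge\Theta)\cdot\psi_0,\psi_0\rangle .
\]
Now $\dv_ge_c=\frac12(X_ch_{bb}-X_bh_{cb})+O(r^{-1-2q})$, so the first term contributes $c_0m/4$.

To compute $\Theta$, let $(X^a)=(dx^i,\ell\tau)$, so that $e^a=X^a+\frac12h_{ab}X^b+O_1(r^{-2q})$. The expression $X^a\wedge dh_{ab}\wedge X^b$ vanishes by the symmetry of $h$, and hence
\[
\Theta=\ell^2\tau\wedge d\tau+O(r^{-1-2q}).
\]
If $k=0$ this contributes nothing. If $k>0$ the volume form acts on $\psi_0$ by $-1$, and the contribution is $\frac14\ell^2\int_{\mathcal S_r}\tau\wedge d\tau=-\pi^2\ell^2k$. This equals $-c_0k\ell/8$, because $c_0=8\pi^2\ell$.
\end{proof}

\begin{corollary}\label{criterion}
Let $(M,g)$ be complete with $R_g\geq0$, and let $M\setminus U$ be a locally finite union of submanifolds of codimension at least two. Suppose that $D\psi_0$ lies in the $L^2$ closure of $D(C_c^\infty(U))$ for every model spinor. Then the conclusions of Theorem \ref{A} hold.
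\end{corollary}

\begin{proof}
Choose $\xi_j\in C_c^\infty(U)$ with $\|D(\psi_0+\xi_j)\|\to0$. Then \eqref{identity} gives \eqref{main}. Since
\begin{equation}\label{lich}
\|\nabla\xi\|\leq\|D\xi\|\qquad\text{for }\xi\in C_c^\infty(U),
\end{equation}
the $\xi_j$ converge in $\HH$. If equality holds then $\|\nabla(\psi_0+\xi_j)\|\to0$, and we obtain a parallel spinor $\psi$ on $U$ with $r^{-1}(\psi-\psi_0)\in L^2(\E)$. As $r^{-1}\notin L^2(\E)$, independent values of $\psi_0$ at infinity give independent parallel spinors.

It follows that $TU$ has a parallel frame if $k=0$, and $\Lambda^+|_U$ has one if $k>0$. The same is true over $M$, since the bundle is flat by continuity and every loop can be deformed into $U$. Lemma \ref{holonomy} now identifies $M$. The converse was noted in the introduction.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
The group $\pi_1(\E)$ is generated by $\gamma$. Let $M'$ be the cover of $M$ corresponding to $\langle\gamma\rangle\subset\pi_1(M)$, so that $\E$ lifts isometrically to an end $\E'$. By hypothesis, the frame bundle of $M'$ has fundamental group $\langle\hat\gamma\rangle\times\langle\epsilon\rangle$ with $\epsilon\neq1$. Projection to the second factor defines a spin structure on $M'$ which is periodic on $\E'$.

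We claim that $D(C_c^\infty(M'))$ is dense in $L^2$. A spinor $\phi\in L^2$ orthogonal to it satisfies $D\phi=0$. By completeness there are compactly supported cut-offs $\chi_j\to1$ with $\sup|\nabla\chi_j|\to0$, and then $\|D(\chi_j\phi)\|\to0$. Inequalities \eqref{lich} and \eqref{hardy} force $\phi=0$.

Corollary \ref{criterion} thus applies to $M'$, and gives \eqref{main}. In the case of equality $M'\setminus\E'$ is precompact. Hence $\E'$ is the whole preimage of $\E$, and $M'=M$. \qed

\section{Circle Actions With Isolated Fixed Points}\label{sec4}

Throughout this section we assume the hypotheses of Theorem \ref{B}(i). The manifold need not be spin, so we work on the free part of the action and show that invariant spinors produce no boundary terms along its complement.

\subsection{The spin structure}
Let $\varphi_t$, $t\in\R/2\pi\Z$, denote the action, $Z$ its fixed set, and $U$ the set on which it is free. Far out in $\E$, the orbits are uniformly close to those of $V$. The isotropy groups there lie in a small neighborhood of the identity, and so are trivial. We may therefore assume that $\E\subset U$; in particular the action is effective.

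At a point with isotropy $\Z_p$, a slice is a ball in $\C\times\R$, on which $\Z_p$ acts faithfully by rotations of $\C$. Thus $M\setminus U$ is a locally finite union of points and surfaces. Moreover $Q=(M\setminus Z)/U(1)$ is an orientable 3-manifold, with charts $(z,y)\mapsto(z^p,y)$ in Fermi coordinates about these surfaces. Choose a spin structure on $Q$. Since $TU$ is the sum of $\R T$ and the pullback of $TQ$, we obtain a spin structure on $U$ to which the action lifts.

\begin{lemma}\label{quotientspin}
This spin structure is periodic on $\E$. If the action is almost free, it extends to $M$.
\end{lemma}

\begin{proof}
The orbit of a frame under $\varphi_t$ lifts to a closed loop. As $[T,e_a]=O(r^{-1-q})$, the restriction of $(e_a)$ to a distant orbit is close to such a loop of frames, and hence also lifts. A distant orbit is homotopic to the fiber, which generates $\pi_1(\E)$. The last statement holds because spin structures extend over isolated points in dimension four.
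\end{proof}

\subsection{Exceptional orbits}
The next lemma rests on the essential self-adjointness of the Dirac operator on a cone of angle at most $2\pi$, which goes back to Chou \cite{Chou}. We include the argument.

\begin{lemma}\label{domain}
Let $\phi$ be an invariant spinor on $U$ with $\phi,D\phi\in L^2(U)$, vanishing outside a compact subset of $M\setminus Z$. Then there are $\xi_j\in C_c^\infty(U)$ with $\xi_j\to\phi$ and $D\xi_j\to D\phi$ in $L^2$. In particular, $|\phi|\in H^1(M)$ and $\|\nabla|\phi|\|\leq\|D\phi\|$.
\end{lemma}

\begin{proof}
The last assertion follows from the first by \eqref{lich} and Kato's inequality. Use an invariant orthonormal frame whose last vector is $T/|T|$. The connection coefficients with three horizontal indices are those of the quotient metric $\bar g$, and the others are bounded by $C|\nabla T|/|T|$. On invariant spinors, $D$ is therefore $\bar D\oplus(-\bar D)$ plus a term of order zero which is locally bounded on $M\setminus Z$, where $\bar D$ is the Dirac operator of $\bar g$. It suffices to prove the statement for $\bar D$. By a partition of unity and interior regularity, we may work in a small slice with isotropy $\Z_p$.

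Write $z=\rho e^{i\vartheta}$. The frame $(\partial_\rho,\rho^{-1}\partial_\vartheta,\partial_y)$ descends to $Q$ and turns once along a meridian of the axis. Since the spin structure extends across the axis in $Q$, the components of a spinor in this frame change sign under $\vartheta\mapsto\vartheta+2\pi/p$. In the Cartesian frame of the slice, our spinors are thus sums of the possibly two-valued modes
\[
\big(u(\rho,y)e^{i(\kappa-\frac12)\vartheta},\ v(\rho,y)e^{i(\kappa+\frac12)\vartheta}\big),\qquad\kappa\in p\,(\Z+\tfrac12).
\]
Let $L^2_p$ be the space of square integrable spinors of this kind on $\C\times\R$. Let $H_p$ be the $H^1$ closure of the smooth ones with compact support away from the axis.

For the flat operator $D_0$ we have $\|(D_0\pm i)w\|^2=\|\nabla w\|^2+\|w\|^2$ on $H_p$. We claim that $D_0\pm i:H_p\to L_p^2$ is onto. Otherwise there is a nonzero $w\in L_p^2$ with $D_0w=\pm iw$ off the axis. After a Fourier transform in $y$, with dual variable $\zeta$, each mode satisfies
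\[
(\zeta\mp i)u=i\Big(\partial_\rho+\frac{\kappa+\frac12}{\rho}\Big)v,\qquad(-\zeta\mp i)v=i\Big(\partial_\rho-\frac{\kappa-\frac12}{\rho}\Big)u .
\]
Thus $u$ and $v$ solve modified Bessel equations in the variable $\rho\sqrt{1+\zeta^2}$, of orders $|\kappa-\frac12|$ and $|\kappa+\frac12|$. One of these orders is $|\kappa|+\frac12\geq1$, and for such an order no nonzero solution lies in $L^2(\rho\,d\rho)$. So one of $u,v$ vanishes, and by the system the other does too. This proves the claim.

The metric $\bar g$ is smooth and $\Z_p$-invariant on the slice. After a dilation and a cut-off, we may assume that it is defined on $\C\times\R$ and is as close to the flat metric in $C^1$ as we wish. Identify the spinor bundles by symmetric orthonormalization. Then both operators $\bar D\pm i:H_p\to L_p^2$ are isomorphisms. If $w,\bar Dw\in L^2_p$, choose $w'\in H_p$ with $(\bar D+i)w'=(\bar D+i)w$. The difference $w-w'$ is orthogonal to $(\bar D-i)H_p=L_p^2$, and therefore $w\in H_p$.
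\end{proof}

\begin{proposition}\label{vanish}
An invariant spinor $\phi\in L^2(U)$ with $D\phi=0$ vanishes.
\end{proposition}

\begin{proof}
If $\chi$ is an invariant cut-off with compact support in $M\setminus Z$, then Lemma \ref{domain} gives
\begin{equation}\label{cacc}
\int_M|\nabla(\chi|\phi|)|^2\leq\int_M|\nabla\chi|^2|\phi|^2 .
\end{equation}
In particular $|\phi|\in H^1_{loc}(M\setminus Z)$. This function is weakly subharmonic on $U$ because $R_g\geq0$, and hence on $M\setminus Z$ because surfaces have zero capacity.

Let $\varrho$ be the distance to a fixed point. Since $\phi\in L^2$, the mean value inequality gives $|\phi|=o(\varrho^{-2})$. Comparison with arbitrarily small multiples of the Green's function then shows that $|\phi|$ is bounded near that point. Cutting off at distance $\delta$ from it thus costs $O(\delta^2)$ on the right of \eqref{cacc}. Combining such cut-offs with slowly varying functions of the distance to an orbit, we find $\chi_j\to1$ almost everywhere for which the right-hand side tends to zero. By \eqref{hardy}, $\phi=0$.
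\end{proof}

\subsection{Proof of Theorem \ref{B}(i)}
The closure of $D(C_c^\infty(U))$ is preserved by the action, so by Proposition \ref{vanish} it contains every invariant $L^2$ spinor. Let $\psi_0$ be a model spinor, which we may take to be supported far out in $\E$, and let $\bar\psi_0$ be its average under the action. Since $[T,e_a]=O(r^{-1-q})$ and the action is isometric, both $\bar\psi_0-\psi_0$ and its covariant derivative are $O(r^{-1-q})$. Multiplying by $\chi(r/s)$ and letting $s\to\infty$ shows that $D(\bar\psi_0-\psi_0)$ lies in the closure. So does the invariant spinor $D\bar\psi_0$, and Corollary \ref{criterion} applies. \qed

\section{Negative Definite Manifolds}\label{sec5}

We now assume the hypotheses of Theorem \ref{C}. The curvature of a spin$^c$ connection acts on $\mathbb S^+$ only through its self-dual part. We will remove this part, and then solve the Dirac equation by computing an index. Linear spin$^c$ arguments were used to estimate scalar curvature on closed manifolds by Gursky-LeBrun \cite{GuL}.

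\subsection{Anti-self-dual connections}
For more regular asymptotics, the $L^2$ version of the next lemma follows from \cite{HHM}.

\begin{lemma}\label{selfdual}
A closed self-dual 2-form $\omega\in\HH$ vanishes.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula and \eqref{mean} give $\omega=O(r^{-1/2})$. By the refined Kato inequality $|\nabla\omega|^2\geq\frac32|\nabla|\omega||^2$ of \cite{Seaman}, the function $|\omega|^{1/2}$ is a subsolution of $\Delta+Cr^{-2-q}$ wherever it is positive. For $0<s<1$ and large $r$, the function $r^{-s}$ is a strict supersolution. Apply the maximum principle to $|\omega|^{1/2}/(C'r^{-7/8}+\delta r^{-1/8})$, which tends to zero at infinity, and let $\delta\to0$. This yields $\omega=O(r^{-7/4})$.

We next construct a primitive of $\omega$ on $\mathcal{S}_r$. Let $\bar\omega$ be the average of $\omega|_{\mathcal S_r}$ under the flow of $V$. Cartan's formula gives $\omega-\bar\omega=d\beta_1$ with $\beta_1=O(r^{-7/4})$. The form $\iota_V\bar\omega$ is closed and basic, so it equals $-df$ for a function $f=O(r^{-3/4})$ on the base sphere. Then $\bar\omega-d(f\tau)$ is basic and of size $O(r^{-7/4})$. Since $k\neq0$, it equals $c\,d\tau+d\beta_2$, where $c$ is constant, $c\,d\tau=O(r^{-7/4})$, and $\beta_2=O(r^{-3/4})$. Altogether $\omega|_{\mathcal S_r}=d\alpha$, with
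\[
\alpha=c\tau+\beta,\qquad\beta=O(r^{-3/4}),\qquad d\beta=O(r^{-7/4}).
\]
Our choice of orientation now gives
\[
\int_{\mathcal S_r}\alpha\wedge d\alpha=-4\pi^2kc^2+\int_{\mathcal S_r}\beta\wedge(2c\,d\tau+d\beta)\leq Cr^{-1/2}.
\]
Extend $\alpha$ over the compact region $M_r$ bounded by $\mathcal S_r$. Then $\omega-d\alpha$ defines a relative cohomology class, whose square is nonpositive because $\overline M$ is negative definite. Hence
\[
\int_{M_r}|\omega|^2=\int_{M_r}(\omega-d\alpha)\wedge(\omega-d\alpha)+\int_{\mathcal S_r}\alpha\wedge d\alpha\leq Cr^{-1/2},
\]
and $\omega=0$.
\end{proof}

\begin{corollary}\label{asd}
For each smooth compactly supported self-dual form $\sigma$, there is a smooth 1-form $\mathbf{a}\in L^2$ with $d^+\mathbf a=\sigma$ and $\mathbf a=O(r^{-3/2})$.
\end{corollary}

\begin{proof}
On self-dual forms in $\HH$, the quantity $2\|d^*\omega\|^2-\|\nabla\omega\|^2$ is a curvature term, and is a compact quadratic form. By Lemma \ref{selfdual} it follows that $\|\nabla\omega\|\leq C\|d^*\omega\|$. The Lax-Milgram theorem gives $\omega\in\HH$ with $d^+d^*\omega=\sigma$. The form $\mathbf a=d^*\omega\in L^2$ is coclosed, and is therefore harmonic where $d^+\mathbf a=0$. Its decay follows from the Bochner formula and \eqref{mean}.
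\end{proof}

\subsection{The index}
By Donaldson's theorem \cite{Donaldson}, the intersection form of $\overline M$ has an orthogonal basis $E_1,\dots,E_b$ of classes of square $-1$. Our hypothesis says that, after changing signs and order, $[\Sigma_\infty]=E_1+\dots+E_k$. This is automatic for $k\leq3$, since the squares of the coefficients of $[\Sigma_\infty]$ add up to $k$. Choose a spin$^c$ structure on $\overline M$ whose first Chern class is dual, modulo torsion, to the characteristic vector $E_1+\dots+E_b$.

Its restriction to a tubular neighborhood $\mathcal N$ of $\Sigma_\infty$ is determined by the number $c_1\cdot\Sigma_\infty=-k=\Sigma_\infty\cdot\Sigma_\infty$. It is therefore the product of the spin structure of $\Sigma_\infty$ with the canonical spin$^c$ structure of the complex normal line. Off the zero section the pullback of this line is tautologically trivial, and the structure reduces to the spin structure pulled back from $S^2$. The latter is periodic, because the fiber rotation lifts to it. Let $A_0$ be a connection on the determinant line over $M$ which is trivial on $\E$ in this trivialization.

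\begin{lemma}\label{index}
The operator $D_{A_0}^+:\HH(\mathbb S^+)\to L^2(\mathbb S^-)$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
In either chirality $\|D_{A_0}\xi\|^2-\|\nabla\xi\|^2$ is a compact quadratic form on $\HH$. Hence the kernel is finite dimensional and the range is closed. The cokernel consists of harmonic spinors in $L^2$, which lie in $\HH$ by a cut-off argument. Thus $D^+_{A_0}$ is Fredholm. This holds for every ALF metric, so the index is unchanged if $g$ is deformed linearly to a metric equal to $g_0$ near infinity.

We use the relative index theorem of Carron \cite{Carron}: if two such operators agree outside compact sets, their indices differ by the difference of the Atiyah-Singer integrals over those sets. Equivalently, the difference may be computed after replacing both ends by the same cap $\mathcal N$.

Compare $M$ with a multi-Taub-NUT space $M_0$ having $k$ centers. Its spin structure is periodic by Lemma \ref{quotientspin}, and its Dirac operator $\HH\to L^2$ is an isomorphism by the proof of Theorem \ref{A}. As a manifold $M_0$ is the minimal resolution of the $A_{k-1}$ singularity, with circle action induced by $(e^{it}z_1,e^{-it}z_2)$. In the complex orientation it has degree $-k$ and signature $1-k$. So $\overline{M_0}$ has signature $-k$, and its spin$^c$ structure has $c_1$ dual to $\Sigma_\infty$. The formula $(c_1^2-\operatorname{sign})/8$ for the index on a closed manifold gives
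\[
\operatorname{ind}D_{A_0}^+=\frac{-b+b}{8}-\frac{-k+k}{8}=0. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{C}}
By Corollary \ref{asd} there is a connection $A=A_0+2i\mathbf a$ with $F_A^+=0$, where $\mathbf a\in L^2$ and $\mathbf a=O(r^{-3/2})$. The spinor connection $\nabla^A=\nabla^{A_0}+i\mathbf a$ defines the same space $\HH$, and $D_A^+-D_{A_0}^+$ is compact. Since $F_A^+=0$ and $R_g\geq0$, we have $\|\nabla^A\xi\|\leq\|D_A^+\xi\|$ on $\HH(\mathbb S^+)$. Thus $D_A^+$ is injective, and by Lemma \ref{index} it is onto.

Let $\psi_0^1,\psi_0^2$ be model spinors which are orthonormal near infinity. The presence of $\mathbf a$ adds $\langle i(\nu\wedge\mathbf a)\cdot\psi_0^l,\psi_0^l\rangle$ to the integrand of \eqref{boundary}. These two terms cancel pointwise, because 2-forms act on $\mathbb S^+$ with zero trace. Hence for $\psi^l=\psi_0^l+\xi^l$, with $\xi^l\in C_c^\infty(\mathbb S^+)$,
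\[
\sum_{l=1}^2\int_M\Big(|\nabla^A\psi^l|^2+\frac14R_g|\psi^l|^2-|D_A\psi^l|^2\Big)=\frac{c_0}{2}\Big(m-\frac{k\ell}{2}\Big).
\]
Since $D_A\psi_0^l\in L^2$, the terms $\|D_A\psi^l\|$ can be made arbitrarily small, and \eqref{main} follows. In the case of equality, the proof of Corollary \ref{criterion} gives a parallel frame of $\mathbb S^+$, and thus of $\Lambda^+\cong\mathfrak{su}(\mathbb S^+)$. Lemma \ref{holonomy} completes the proof. \qed

\section{Positivity for Noncontractible Fibers}\label{sec6}

We turn to Theorem \ref{D}(i). If $\gamma$ is contractible then $\hat\gamma\in\{1,\epsilon\}$. The hypothesis then reads $\hat\gamma=1\neq\epsilon$, and Theorem \ref{A} applies. So assume that $\gamma$ is not contractible. Cutting the other ends along distant level sets of $r$, we obtain a manifold with one ALF end and compact, possibly empty, strictly mean convex boundary.

\subsection{Compactification}
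We follow the strategy of Lohkamp \cite{Lohkamp}, which was applied to trivial bundles in \cite{LSZ,CLSZ}. Two copies of the manifold are used so that their degrees cancel. We need the following theorem of Schoen-Yau (\cite{SY2} for $n\leq7$, and \cite[Theorem 1.3]{SY3} in general). On a closed oriented $n$-manifold of positive scalar curvature, the homology class dual to a product of $n-2$ integral cohomology classes of degree one is represented by 2-spheres.

\begin{proposition}\label{positive}
Let $(M,g)$ be a one-ended ALF manifold with $R_g\geq0$ and compact, possibly empty, strictly mean convex boundary. If $\gamma$ is not contractible, then $m\geq0$.
\end{proposition}

\begin{proof}
Suppose that $m<0$. Fix a large flat cubical torus $\mathbb T^{n-1}$, and an embedded ball $B$ in it containing two disjoint closed balls of radius $3$. Remove the two concentric unit balls. Over the remainder choose a circle bundle with connection which is the model bundle over the first annulus $1\leq|x|\leq3$, and its pullback by a reflection over the second. The two degrees are opposite, so the bundle can be taken to be trivial outside $B$. If $k=0$ we use the trivial connection. Give the total space $\Omega$ the metric $s^2dx^2+\ell^2\tau^2$. Its scalar curvature is $O(s^{-4})$ if $k>0$, and zero otherwise.

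Glue in two copies of $(M\setminus\{r>2s\},g_s)$, identifying their annuli $A_s$ with the parts of $\Omega$ over $1\leq|x|\leq2$ and using $g_s$ there. The result is a compact oriented manifold $N$ with $R\geq0$ outside $\Omega$. By \eqref{cut},
\[
\sup_\Omega|R|\leq Cs^{-2-q},\qquad\int_\Omega R=2c_0|m|+o(1).
\]
On $\Omega$ the metric is at most $Cs^2$ times a fixed metric, and the volume form is comparable to $s^{n-1}$ times a fixed one. By the Poincar\'e inequality, any function on $\Omega$ can be written $u=c+w$ with $c$ constant and $\|w\|\leq Cs\|\nabla u\|$. Therefore, for some $\delta>0$,
\begin{multline*}
\int_\Omega(a_n|\nabla u|^2+Ru^2)\geq(\delta-Cs^{-q})s^{-2}\|w\|^2\\
-Cs^{\frac{n-3}{2}-q}\,|c|\,s^{-1}\|w\|+(2c_0|m|+o(1))c^2 .
\end{multline*}
This is positive definite for large $s$. Hence the conformal Laplacian of $N$ has positive first Neumann eigenvalue, and $N$ has a metric of positive scalar curvature with strictly mean convex boundary. By \cite[Theorem 5.7]{GL1} its double $N'$ admits positive scalar curvature. If $\partial N=\emptyset$ we put $N'=N$.

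Let $\Sigma\subset\Omega$ be the 2-torus over a coordinate circle $t$ of $\mathbb T^{n-1}$ which avoids $\overline B$. Collapsing $B$ gives a map $N'\to\mathbb T^{n-1}$, and $\Sigma$ is dual to the product of the pullbacks of the other $n-2$ coordinate classes. So $[\Sigma]$ is represented by spheres in $N'$, and by folding the same is true in $N$. Its image in the group homology $H_2(\pi_1N)$ must vanish.

On the other hand, write $N=N_0\cup\big((\mathbb T^{n-1}\setminus B)\times S^1\big)$. Let $\Gamma\subset\pi_1N_0$ be the cyclic group generated by the fiber. By van Kampen's theorem, $\pi_1N_0$ consists of two copies of $\pi_1M$ amalgamated along $\langle\gamma\rangle$, so $\Gamma\neq1$. Moreover
\[
\pi_1N=\pi_1N_0*_\Gamma(\Gamma\times\Z^{n-1}).
\]
Since $H_2(\Gamma)=0$, the Mayer-Vietoris sequence shows that $H_2(\Gamma\times\Z^{n-1})$ injects into $H_2(\pi_1N)$. The class of $\Sigma$ is the nonzero element $\gamma\otimes t$ of the K\"unneth summand $\Gamma\otimes\Z^{n-1}$. This is a contradiction.
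\end{proof}

\subsection{Ricci flat ends of zero mass}
The next argument is a version of the Bochner mass formulas in \cite{Bartnik,CLSZ,KW,Minerbe1} which needs no asymptotic expansion.

\begin{lemma}\label{ricciflat}
A complete Ricci flat manifold with an ALF end of mass zero is isometric to $\R^{n-1}\times S^1$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{smarr}
\lim_{r\to\infty}\int_{\mathcal S_r}\partial_rh_{nn}=(n-3)c_0m .
\end{equation}
Average the functions $h_{ab}$ over the fibers, and extend the averages $\bar h_{ab}$ smoothly to $\R^{n-1}$. Let $G$ be the linearized Einstein tensor of $\bar h$, viewed as a tensor on flat $\R^{n-1}\times S^1$. Then $\partial_iG_{ij}=0$ and
\[
G_{ii}=\tfrac12\Delta\bar h_{nn}-\tfrac{n-3}{2}\,\partial_i(\partial_j\bar h_{ij}-\partial_i\bar h_{aa}).
\]
Averaging commutes with $X_i$ and annihilates $X_n$ derivatives. The horizontal components of the Einstein tensor of $g_0$ are $O(r^{-4})$, and vanish if $k=0$. Thus $\Ric_g=0$ implies $G_{ij}=O(r^{-2-2q})$. Integrating $\partial_i(G_{ij}x^j)=G_{ii}$ over large balls gives \eqref{smarr}.

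Let $y^i$ be any smooth functions on $M$ equal to $x^i$ for large $r$. Up to $O(r^{-1-2q})$ we have $\partial_\nu|\nabla x^i|^2=-\partial_rh_{ii}$ (no sum) and $\Delta x^i=\frac12X_ih_{aa}-X_ah_{ia}$. The Bochner formula then gives
\[
\sum_i\int_M\big(|\nabla^2y^i|^2-(\Delta y^i)^2\big)=\lim_{r\to\infty}\int_{\mathcal S_r}\Big(\mathbb U+\frac12\partial_rh_{nn}\Big)=\frac{n-1}{2}c_0m=0 .
\]
A complete manifold of infinite volume has no nonzero harmonic functions in $L^2$, so $\Delta(C_c^\infty)$ is dense in $L^2$. We can therefore modify the $y^i$ on compact sets so that $\|\Delta y^i\|\to0$, and hence $\|\nabla dy^i\|\to0$. By \eqref{hardy} the forms $dy^i$ converge to parallel forms $\alpha^i$ with $r^{-1}(\alpha^i-dx^i)\in L^2(\E)$. These are independent, and together with $\star(\alpha^1\wedge\dots\wedge\alpha^{n-1})$ they form a parallel coframe. Now apply Lemma \ref{holonomy}.
\end{proof}

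\subsection{Proof of Theorem \ref{D}(i)}
Proposition \ref{positive} gives $m\geq0$. Suppose that $m=0$, and let $\sigma$ be a compactly supported symmetric 2-tensor. Cut the other ends beyond its support. For small $|t|$, apply Lemma \ref{conformal} to $g+t\sigma$ with $b=R_{g+t\sigma}-R_g$. The resulting metric satisfies the hypotheses of Proposition \ref{positive}, so its mass $m_t$ obeys
\[
0\leq c_0m_t=t\int_M\langle\Ric_g,\sigma\rangle+O(t^2).
\]
As $t$ may have either sign, $\Ric_g=0$, and Lemma \ref{ricciflat} applies. \qed

\section{Manifolds With Negative Mass}\label{sec7}

The remaining statements follow by gluing from a single explicit family.

\subsection{The basic examples}
Let $L_k$ be the plane bundle associated with $\mathcal S\to S^{n-2}$. Thus $L_0=\R^2\times S^{n-2}$, and with our orientation $L_1=\R^4\#\CP^2$. The metrics below are slight modifications of the Euclidean Reissner-Nordstr\"om \cite{BH} and charged Taub-bolt metrics.

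\begin{lemma}\label{bubble}
The mass is unbounded below on $L_k$, among $U(1)$-invariant metrics which have $R>0$ near the zero section. It is also unbounded below on $L_k\#Y$, for any closed $Y$ admitting positive scalar curvature.
\end{lemma}

\begin{proof}
Put $\mu=k\ell/4$ and $w=(r^2-\mu^2)^{(n-2)/2}$, recalling that $\mu=0$ unless $n=4$. For $r\geq r_1>\mu$ consider
\[
g=\frac{dr^2}{f}+(r^2-\mu^2)g_{S^{n-2}}+f\ell^2\tau^2,\qquad f=1-\frac{P(r)}{w}.
\]
The warped product and O'Neill formulas give $R_g=P''/w$. Choose $P''\geq0$ smooth and compactly supported, with $P''(r_1)>0$ and integral $1$. Prescribe
\[
P(r_1)=w(r_1),\qquad P'(r_1)=w'(r_1)-\frac2\ell w(r_1).
\]
These conditions say that $f(r_1)=0$ and $\ell f'(r_1)=2$, so that $g$ closes smoothly at the zero section. As $r_1\to\infty$ we have $P'(r_1)\to-\infty$. For large $r_1$ it follows that $P'<0$, and hence $f>0$ on $(r_1,\infty)$. Finally $f=1-P'(\infty)r^{3-n}+O_2(r^{2-n})$, so $g$ is ALF with $m=P'(\infty)=P'(r_1)+1$.

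The second assertion follows from the connected sum construction of \cite{GL2,SY2}, which changes the metrics only near two points at which $R>0$.
\end{proof}

\subsection{Proof of Theorem \ref{B}(ii) and Corollary \ref{degone}}
Near a fixed surface, the orbit space is a manifold with that surface as boundary. Join it to $\partial\E/U(1)$ by an embedded arc through the free part, which is connected. The preimage of a neighborhood of the arc is a handle $D^2\times D^2$ attached to $\E$, on which $U(1)$ rotates the first factor. The disc bundle in $L_k$ is the union of two such pieces, one over each hemisphere. Thus the union of $\E$ and the handle is equivariantly $L_k$ minus an invariant ball, centered on the zero section.

It follows that $M=L_k\#Y$ equivariantly, where the closed $U(1)$-manifold $Y$ has a fixed surface. By a theorem of Wiemeler \cite{Wiemeler}, a closed connected $U(1)$-manifold with a fixed component of codimension two has an invariant metric of positive scalar curvature. The connected sum in Lemma \ref{bubble} can be performed equivariantly at fixed points \cite{BB}. This proves Theorem \ref{B}(ii).

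The first part of Corollary \ref{degone} follows from Theorems \ref{A} and \ref{C}, since the compactification of $\R^4\#Y$ is $Y\#\overline{\CP}{}^2$. In the remaining case the intersection form of $Y$ is odd and not negative definite. By the classification of indefinite forms and \cite{Donaldson,Freedman}, $Y$ is homeomorphic to $Y'=a\CP^2\#b\overline{\CP}{}^2$ with $a\geq1$. Then $\R^4\#Y'$ is the connected sum of $L_1$ with a closed manifold of positive scalar curvature, and Lemma \ref{bubble} applies. \qed

\subsection{Proof of Theorem \ref{D}(ii)}
We start with a topological observation. Let $S^1\times D^{n-1}$ be embedded in a manifold $Y^n$, and suppose that the product frame along its core is freely homotopic to $\epsilon$. Write $Y=Y\#S^n$, where
\[
S^n=(S^1\times D^{n-1})\cup(D^2\times S^{n-2}).
\]
The frame along the core of this standard tube is also homotopic to $\epsilon$, because it is an orbit of a rotation with fixed set $S^{n-2}$. By the Smale-Hirsch theorem \cite{Hirsch} the two framed circles are regularly homotopic. Since $n\geq4$, they are isotopic by general position. Therefore the complement of the given tube is $Y\#(D^2\times S^{n-2})$, compatibly with the parametrization of the boundary.

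\emph{The case of degree zero.} Fix a metric $\bar g$ on $S^{n-1}$ which contains a flat ball of radius $2$ and has $R_{\bar g}\geq0$, $R_{\bar g}\not\equiv0$; the boundary of a suitable convex body will do. Remove the concentric unit ball, and give the product $\Omega$ of the remainder with $S^1$ the metric $s^2\bar g+\ell^2d\theta^2$. Glue in $(M\setminus\{r>2s\},g_s)$ as in Proposition \ref{positive}, obtaining a closed manifold $Y$. On $\Omega$ we have $R=s^{-2}R_{\bar g}+O(s^{-2-q})$. Hence, for some $\delta>0$,
\[
\int_\Omega(a_n|\nabla u|^2+Ru^2)\geq(\delta-Cs^{-q})s^{-2}\int_\Omega u^2 .
\]
For large $s$ the conformal Laplacian of $Y$ is positive, so $Y$ admits positive scalar curvature. The truncated $M$ is the complement of a tube in $Y$ whose frame represents $\hat\gamma=\epsilon$. By the observation $M=L_0\#Y$, with the model ends identified, and Lemma \ref{bubble} applies.

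\emph{The general case.} Let $g_L$ be a metric on $L_0$ from Lemma \ref{bubble}, with the same $\ell$ and with mass $m_L$. Choose $x_0\in\R^{n-1}$ with $|x_0|=10s$, and put $r'=|x-x_0|$. In a radial gauge over $\{r'\leq3s\}$, the metric $g$ differs from the flat product by $O_2(s^{-q})$. Replace the tube $\{r'\leq s\}$ by the region $\{r\leq s\}$ of $L_0$. On $A'=\{s\leq r'\leq2s\}$ use the metric
\[
g'=\chi(r'/s)g_L+(1-\chi(r'/s))g .
\]
By the observation, the new manifold is $M\#(S^2\times S^{n-2})$.

The expansion \eqref{scal} about the flat product and the integrability of $R_g$ show that the mass flux of $g$ through $\{r'=2s\}$ is $o(1)$. Consequently $R_{g'}=O(s^{-2-q})$ on $A'$, and $\int_{A'}R_{g'}=-c_0m_L+o(1)$. Let $b=\eta R_{g'}$, where $0\leq\eta\leq1$ is supported in $A'$ and equals $1$ for $\frac43s\leq r'\leq\frac53s$. Then $R_{g'}-b\geq0$, and still $\int b=-c_0m_L+o(1)$.

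Scaling \eqref{hardy} on the region $\{r\geq s,\ r'\geq s\}$ shows that Lemma \ref{conformal} applies with $\Lambda=Cs$. Since $\Lambda^2\|b\|^2=O(s^{n-3-2q})$, we obtain an ALF metric with nonnegative scalar curvature and mass $m+m_L+o(1)$. The number $m_L$ may be arbitrarily negative, which completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AKK} A. Alaee, M. Khuri, and H. Kunduri, \emph{A comparison theorem for the mass of ALE and ALF toric 4-manifolds}, arXiv:2605.12352.

\bibitem{Bartnik} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986), 661--693.

\bibitem{BB} L. B\'erard Bergery, \emph{Scalar curvature and isometry group}, Spectra of Riemannian Manifolds, Kaigai, Tokyo, 1983, 9--28.

\bibitem{BH} D. Brill and G. Horowitz, \emph{Negative energy in string theory}, Phys. Lett. B \textbf{262} (1991), 437--443.

\bibitem{Carron} G. Carron, \emph{Un th\'eor\`eme de l'indice relatif}, Pacific J. Math. \textbf{198} (2001), 81--107.

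\bibitem{CLSZ} J. Chen, P. Liu, Y. Shi, and J. Zhu, \emph{Incompressible hypersurface, positive scalar curvature and positive mass theorem}, arXiv:2112.14442.

\bibitem{Chou} A. Chou, \emph{The Dirac operator on spaces with conical singularities and positive scalar curvatures}, Trans. Amer. Math. Soc. \textbf{289} (1985), 1--40.

\bibitem{Dai} X. Dai, \emph{A positive mass theorem for spaces with asymptotic SUSY compactification}, Comm. Math. Phys. \textbf{244} (2004), 335--345.

\bibitem{Donaldson} S. Donaldson, \emph{The orientation of Yang-Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem{Freedman} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{GP} G. Gibbons and M. Perry, \emph{Soliton-supermultiplets and Kaluza-Klein theory}, Nuclear Phys. B \textbf{248} (1984), 629--646.

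\bibitem{GL1} M. Gromov and H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. \textbf{111} (1980), 209--230.

\bibitem{GL2} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980), 423--434.

\bibitem{GuL} M. Gursky and C. LeBrun, \emph{Yamabe invariants and spin$^c$ structures}, Geom. Funct. Anal. \textbf{8} (1998), 965--977.

\bibitem{HHM} T. Hausel, E. Hunsicker, and R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. \textbf{122} (2004), 485--548.

\bibitem{Hirsch} M. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. \textbf{93} (1959), 242--276.

\bibitem{KW} M. Khuri and J. Wang, \emph{Mass lower bounds for asymptotically locally flat manifolds}, arXiv:2509.03014.

\bibitem{KO} D. Kim and T. Ozuch, \emph{Ricci flow on ALF manifolds}, arXiv:2510.21997.

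\bibitem{LS} J. Lee and R. Sorkin, \emph{Derivation of a Bogomol'ny inequality in five-dimensional Kaluza-Klein theory}, Comm. Math. Phys. \textbf{116} (1988), 353--364.

\bibitem{LSZ} P. Liu, Y. Shi, and J. Zhu, \emph{Positive mass theorems of ALF and ALG manifolds}, arXiv:2103.11289.

\bibitem{Lohkamp} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. \textbf{313} (1999), 385--407.

\bibitem{Minerbe1} V. Minerbe, \emph{A mass for ALF manifolds}, Comm. Math. Phys. \textbf{289} (2009), 925--955.

\bibitem{Minerbe2} V. Minerbe, \emph{Rigidity for multi-Taub-NUT metrics}, J. Reine Angew. Math. \textbf{656} (2011), 47--58; arXiv:0910.5792.

\bibitem{SY1} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.

\bibitem{SY2} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

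\bibitem{SY3} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surveys in Differential Geometry \textbf{24}, International Press, 2022, 441--480; arXiv:1704.05490.

\bibitem{Seaman} W. Seaman, \emph{Harmonic two-forms in four dimensions}, Proc. Amer. Math. Soc. \textbf{112} (1991), 545--548.

\bibitem{Wiemeler} M. Wiemeler, \emph{Circle actions and scalar curvature}, Trans. Amer. Math. Soc. \textbf{368} (2016), 2939--2966.

\bibitem{Witten1} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\bibitem{Witten2} E. Witten, \emph{Instability of the Kaluza-Klein vacuum}, Nuclear Phys. B \textbf{195} (1982), 481--492.

\end{thebibliography}

\end{document}
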